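\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\osc}{osc}

\title[Harnack inequality for arbitrary Monge--Amp\`ere measures]{Harnack inequality for the linearized Monge--Amp\`ere equation without assumptions on the Monge--Amp\`ere measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
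\begin{abstract}
We prove a Harnack inequality for the linearized Monge--Amp\`ere equation, in every dimension, that needs no upper bound, lower bound or doubling property of the Hessian determinant. The potential enters the constant only through its Lipschitz norm and its modulus of convexity at one scale. Strict convexity turns out to be necessary and sufficient for a Harnack inequality that is stable under uniform perturbations of the potential. Applications include a Harnack inequality for the difference of two Aleksandrov solutions with the same arbitrary measure, interior determinant estimates for singular Abreu equations, and Liouville theorems.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

In this paper, we remove the hypothesis on the Monge--Amp\`ere measure from the Harnack inequality of Caffarelli and Guti\'errez \cite{CG}, and we identify strict convexity as the exact condition that replaces it. In the regularity theory of fourth order equations of Monge--Amp\`ere type, including Le's work on singular Abreu equations \cite{L2}, a Harnack inequality becomes available only after the Hessian determinant has been bounded from both sides. Our inequality is available beforehand, and it produces such bounds. It also applies to equations whose right-hand side is an arbitrary measure.

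\subsection{Linearized Monge--Amp\`ere equations with arbitrary determinant}
Let $\Omega\subset\R^n$ ($n\geq2$) be open and convex. We call $u$ a \emph{potential} on $\Omega$ if $D^2u>0$ and $u\in C^{3,\alpha}_{\rm loc}(\Omega)$ for some $\alpha\in(0,1)$. This regularity is qualitative, and no estimate will depend on it. We write
\[
U=(U^{ij})=(\det D^2u)(D^2u)^{-1},\qquad d\mu=\det D^2u\,dx,
\]
and we denote the tangent planes and the sections of $u$ by
\[
\ell_x(y)=u(x)+Du(x)\cdot(y-x),\qquad S_u(x,h)=\{y\in\Omega:\ u(y)<\ell_x(y)+h\}.
\]
Since $U$ is divergence free, the linearized Monge--Amp\`ere equation has two forms:
\begin{equation}\label{LMA}
U^{ij}D_{ij}v=\dv(UDv)=0.
\end{equation}

Caffarelli and Guti\'errez \cite{CG} proved the Harnack inequality for \eqref{LMA} on sections under an $A_\infty$-type condition on $\mu$, which holds when $\det D^2u$ lies between two positive constants. Maldonado \cite{M2} weakened this to the doubling condition. Assuming two-sided determinant bounds, Le treated nondivergence operators comparable to $U^{ij}D_{ij}$ with drifts \cite{L1} and with twisted conditions \cite{L2}. The recent advances \cite{CGLWZ,RW,WZ} also assume two-sided bounds. All these hypotheses control the sections at every small scale.

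The closest result beyond doubling that we know of is due to Jin, Li, Tran and Tu \cite{JLTT}. They consider periodic measures, on sections much larger than the period. For subsolutions they obtain a dichotomy between an $L^\infty$ bound and exponential growth, and this leads to a Harnack inequality with an error term.

We assume neither doubling nor periodicity. For a convex function $u$ on $\Omega$, define the modulus of convexity
\[
\omega_u(r)=\inf\Big\{u(x)+u(y)-2u\Big(\frac{x+y}2\Big):\ x,y\in\Omega,\ |x-y|\geq r\Big\}.
\]
Fix $M,\Lambda\geq1$, and suppose that
\begin{equation}\label{size}
\diam\Omega\leq M,\qquad \diam Du(\Omega)\leq M.
\end{equation}
In order to include twisted equations, we work with the operators
\[
\cL v=\frac{\dv(ADv)}{\det D^2u},
\]
where $A\in C^{1,\alpha}_{\rm loc}(\Omega)$ is a symmetric matrix field such that
\begin{equation}\label{struct}
\Lambda^{-1}U\leq A\leq\Lambda U,\qquad |\dv A|\leq\Lambda\det D^2u.
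\end{equation}
The choice $A=U$ is always allowed and gives \eqref{LMA}. Throughout,
\[
\Omega_s=\{x\in\Omega:\dist(x,\p\Omega)>s\},\qquad \|v\|_{p,E}=\|v\|_{L^p(E,\mu)},\qquad n'=\frac n{n-1}.
\]

Here is the main result of the paper.

\begin{thm}[Harnack inequality for arbitrary Monge--Amp\`ere measures]\label{main}
Let $u$ be a potential on $\Omega$, and assume \eqref{size} and \eqref{struct}. Suppose that, for one pair of numbers $r,h>0$,
\begin{equation}\label{mod}
\omega_u(r)\geq h,
\end{equation}
and set $\delta=(2n+5)r$. There is $C=C(n,\Lambda,M,h)$ such that the following hold for all nonnegative $v\in W^{2,n}_{\rm loc}(\Omega)$ and all $f\in L^n(\Omega,\mu)$.
\begin{enumerate}
\item[(i)] If $\cL v\geq-\Lambda v-|f|$ in $\Omega$, then
\[
\sup_{\Omega_\delta}v\leq C\big(\|v\|_{1,\Omega_r}+\|f\|_{n,\Omega}\big).
\]
\item[(ii)] If $\cL v\leq\Lambda v+|f|$ in $\Omega$, then
\[
\|v\|_{n',\Omega_r}\leq C\Big(\inf_{\Omega_r}v+\|f\|_{n,\Omega}\Big).
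\]
\end{enumerate}
In particular, every nonnegative solution of \eqref{LMA} in $\Omega$ satisfies
\begin{equation}\label{HI}
\sup_{\Omega_\delta}v\leq C(n,M,h)\inf_{\Omega_\delta}v.
\end{equation}
\end{thm}

Nothing is required of $u$ below the scale $r$. For example, $u$ may be arbitrarily close to a piecewise affine function, and $\mu$ to a finite sum of Dirac masses.

Part (ii) will follow from an estimate on a single section, in which \eqref{mod} is not needed.

\begin{thm}[Weak Harnack inequality on one section]\label{weak}
Let $u$ be a potential on $\Omega$, and assume \eqref{size} and \eqref{struct}. Write $S_t=S_u(x_0,t)$, and suppose that $S_h\subset\subset\Omega$. If $v\in W^{2,n}_{\rm loc}(\Omega)$ satisfies $v\geq0$ and $\cL v\leq\Lambda v+|f|$ in $S_h$, then
\[
\|v\|_{n',S_{h/4}}\leq C(n,\Lambda,M,h)\Big(\inf_{S_{h/4}}v+\|f\|_{n,S_h}\Big).
\]
\end{thm}

Theorems \ref{main} and \ref{weak} are proved in Section \ref{HI_sect}. Unlike doubling, a positive lower bound for $\omega_u(r)$ survives uniformly small perturbations of $u$. This leads to a characterization.

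\begin{thm}[Strict convexity is necessary and sufficient]\label{char}
For a convex function $u_0$ on $\Omega$, the following are equivalent.
\begin{enumerate}
\item[(a)] $u_0$ is strictly convex, that is, it is not affine on any segment.
\item[(b)] For every ball $B=B_\rho(x_0)\subset\subset\Omega$ there are $\e,C>0$ with this property: if $u$ is a potential on $B$ with $|u-u_0|\leq\e$, then every nonnegative solution of \eqref{LMA} in $B$ satisfies
\[
\sup_{B_{\rho/2}(x_0)}v\leq C\inf_{B_{\rho/2}(x_0)}v.
\]
\end{enumerate}
\end{thm}

\begin{rem} We comment on the scope of these results.
\begin{enumerate}
\item If $|u-|x|^2/2|\leq\e(n)$ in $B_1$, then the Harnack inequality holds in $B_{1/2}$ with a dimensional constant, whatever $\det D^2u$ may be. The normalized potentials in \cite{JLTT} are shown there to be uniformly close to solutions of $\det D^2\bar u=1$ with zero boundary values. Thus \eqref{HI} applies to them in the interior, with no error term.
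\item If $\mu$ is doubling, the theory of sections (\cite{C}, \cite[Chapter 3]{G}) controls $M$ and $\omega_u$ in the interior of each normalized section. So \eqref{HI} contains the affine invariant Harnack inequalities for \eqref{LMA} in \cite{CG,M2}.
\item For \eqref{HI}, it suffices that $u\in C^2(\Omega)$ and $D^2u>0$. Indeed, the mollifications of $u$ satisfy \eqref{size} and \eqref{mod} on $\Omega_s$, and $v$ solves the corresponding equations with right-hand sides tending to $0$ in $L^n(\Omega_s)$. One then lets $s\to0$.
\item Since (i) and (ii) are separate statements, they may be applied to two different operators and two comparable functions. This gives a twisted Harnack inequality in the spirit of \cite{L2}, in which the twisting factors need only be bounded between positive constants.
\item The symmetry of $\cL$ is essential to our proof. We do not treat the nondivergence operators with merely measurable coefficients that are allowed in \cite{L1,L2}. We also do not claim a modulus of continuity for $v$ in terms of $\omega_u$ alone.
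\end{enumerate}
\end{rem}

Let us describe the proof of Theorem \ref{main}. The usual proofs of local boundedness iterate over infinitely many scales, and \eqref{mod} gives no information on those. We use instead an exact cancellation between two estimates for the heat kernel of $\cL$. The Aleksandrov--Bakelman--Pucci (ABP) estimate bounds the kernel by $Ct^{-n}$, for every potential. On the other hand, the proportion of heat that leaves a section of height $h$ by time $t$ is at most $Ct/h$. Crossing $n$ sections therefore gains a factor $t^n$, and the kernel is bounded off the diagonal after finitely many steps. A cutoff function built from the tangent planes of $u$ turns this bound into (i). For (ii), we estimate the logarithm of a Green potential in the variable $y=Du(x)$, in which $\mu$ becomes Lebesgue measure.

Several ingredients have a history. The derivation of a Monge--Amp\`ere Sobolev inequality from Green's function estimates appears in \cite{TiW,M1}, and the interpolation argument in Lemma \ref{green} is also used in \cite{RW}. The on-diagonal bound is Nash's argument \cite{N}. Combining such a bound with exit time estimates is a standard method for diffusions; see \cite{B}. Moser's logarithmic estimate \cite{Mo} was combined with Monge--Amp\`ere Poincar\'e inequalities, in the doubling case, by Maldonado \cite{M2}.

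\subsection{Aleksandrov solutions, singular Abreu equations and Liouville theorems}
For any convex function $u$, let $\mu_u(E)=|\p u(E)|$ be its Monge--Amp\`ere measure. Strong maximum principles for Aleksandrov solutions were proved by Jian and Tu \cite{JT}, and a uniform version for periodic measures is obtained by compactness in \cite[Lemma 2.7]{JLTT}. We obtain linear estimates for all measures.

\begin{thm}[Harnack inequality for Aleksandrov solutions]\label{alek}
Let $u_0\leq u_1$ be convex functions on $B_4$ with $|u_0|,|u_1|\leq M$. Suppose that $\omega_{u_0}(\frac1{2n+5})\geq h>0$, the modulus being computed on $B_2$. There is $C=C(n,M,h)$ such that:
\begin{enumerate}
\item[(i)] if $\mu_{u_1}=\mu_{u_0}$, then $\sup_{B_1}(u_1-u_0)\leq C\inf_{B_1}(u_1-u_0)$;
\item[(ii)] if $\mu_{u_1}\leq\mu_{u_0}$, then $(\mu_{u_0}-\mu_{u_1})(B_1)\leq C\inf_{B_1}(u_1-u_0)$.
\end{enumerate}
\end{thm}

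Next, consider singular Abreu equations of the form
\begin{equation}\label{abreu}
U^{ij}D_{ij}w=f,\qquad w=(\det D^2u)^{-1},\qquad |f|\leq K(1+\Delta u).
\end{equation}
They include the equations used in \cite{L2} to approximate the Rochet--Chon\'e model. More generally, as long as $u$ and $Du$ are bounded, $f$ can be the Euler--Lagrange expression of any smooth Lagrangian $F(x,u,Du)$, convex or not. Interior determinant estimates for the affine maximal surface equation and the nonsingular Abreu equation go back to \cite{TW,D}. The estimates for singular equations in \cite{KLWZ,L2} use boundary values of $w$.

\begin{thm}[Interior determinant estimates for singular Abreu equations]\label{det}
Let $u\in W^{4,s}_{\rm loc}(\Omega)$, $s>n$, be a solution of \eqref{abreu} with $D^2u>0$. Assume \eqref{size} and \eqref{mod}. Then, for some $C=C(n,K,M,h)$,
\[
C^{-1}\leq\det D^2u\leq C\quad\text{in }\Omega_{(2n+5)r}.
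\]
\end{thm}

Finally, fix $x_0\in\Omega$ and consider the affine invariant quantity
\[
\Theta(h)=h^{-n}\,|S_u(x_0,2h)|\;\mu(S_u(x_0,2h)).
\]

\begin{cor}[Oscillation decay and Liouville theorems]\label{liou}
Let $u$ be a potential on $\Omega$, and let $v$ solve \eqref{LMA} in $\Omega$.
\begin{enumerate}
\item[(i)] If $S_u(x_0,2h)\subset\subset\Omega$ and $\Theta(h)\leq\Theta_0$, then there is $\theta=\theta(n,\Theta_0)<1$ such that
\[
\osc_{S_u(x_0,h/4)}v\leq\theta\osc_{S_u(x_0,h)}v.
\]
\item[(ii)] If $\Omega=\R^n$, $\liminf_{h\to\infty}\Theta(h)<\infty$ and $v$ is bounded, then $v$ is constant.
\item[(iii)] Let $\Omega=\R^n$, and suppose that $t_ku(R_k\,\cdot)$ converges locally uniformly to a strictly convex function for some $t_k>0$ and $R_k\to\infty$. If $v\geq0$, then $v$ is constant.
\end{enumerate}
\end{cor}

The condition on $\Theta$ in (ii) holds whenever $u$ is comparable to $|x|^p$ near infinity for some $p\geq1$. In that case, for large $h$, we have $|x|\leq Ch^{1/p}$ and $|Du|\leq Ch^{1-1/p}$ on the section of height $2h$ at the minimum point.

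In Section \ref{app_sect}, we derive Theorems \ref{char}, \ref{alek}, \ref{det} and Corollary \ref{liou} from Theorems \ref{main} and \ref{weak}. Section \ref{HI_sect} is independent of Section \ref{app_sect}.

\section{Consequences and sharpness of the Harnack inequality}\label{app_sect}

Equation \eqref{LMA} is preserved by affine changes of variables, by multiplying $u$ by a positive constant, and by adding an affine function to $u$. We use this freely.

\subsection{Singular Abreu equations}
We use the transformation introduced in \cite[Lemma 2.1]{KLWZ} and exploited in \cite{L2}. The point here is that it produces operators satisfying \eqref{struct}.

\begin{proof}[Proof of Theorem \ref{det}]
Subtracting a linear function, we may assume $|Du|\leq M$. Put
\[
H=\tfrac K2|Du|^2,\qquad \eta^\pm=we^{\pm H},\qquad A^\pm=e^{\mp H}U.
\]
Since $U\,DH=K(\det D^2u)Du$, we have
\[
\dv A^\pm=\mp Ke^{\mp H}(\det D^2u)Du,\qquad A^\pm D\eta^\pm=UDw\pm KDu.
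\]
Hence $A^\pm$ satisfy \eqref{struct} with $\Lambda=(1+K+KM)e^{KM^2/2}$. For the associated operators,
\[
\cL^+\eta^+=w(f+K\Delta u)\geq-\Lambda\eta^+,\qquad \cL^-\eta^-=w(f-K\Delta u)\leq\Lambda\eta^-.
\]
Both $\eta^+$ and $\eta^-$ are comparable to $w$. Also $w\,d\mu=dx$, and $\mu(\Omega)=|Du(\Omega)|\leq|B_M|$. The two parts of Theorem \ref{main} therefore give, with $\delta=(2n+5)r$,
\[
\sup_{\Omega_\delta}w\leq C\|w\|_{1,\Omega_r}=C|\Omega_r|,\qquad |\Omega_r|\leq C\|w\|_{n',\Omega_r}\leq C\inf_{\Omega_r}w.
\]
We may assume $\Omega_\delta\neq\emptyset$. Then $\Omega_r$ contains a ball of radius $r$, and \eqref{size} and \eqref{mod} give $h\leq Mr$. Thus $|B_{h/M}|\leq|\Omega_r|\leq|B_M|$, and the theorem follows.
\end{proof}

\subsection{Aleksandrov solutions}
We use three classical facts about the Dirichlet problem for the Monge--Amp\`ere equation on a ball. A smooth positive right-hand side and smooth boundary data give a smooth solution with positive definite Hessian \cite{CNS}. Aleksandrov solutions obey the comparison principle. Finally, solutions converge locally uniformly to the solution of the limiting problem if the boundary data converge uniformly and the measures converge weakly with bounded masses. For the last two facts, see \cite[Sections 1.4 and 1.6]{G}.

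\begin{proof}[Proof of Theorem \ref{alek}]
Let $\varrho_k$, $k\geq2$, be a standard mollifier supported in $B_{1/k}$. For $i=0,1$, let $u_i^k$ be the smooth convex solution of
\[
\det D^2u_i^k=f_i^k:=\mu_{u_i}*\varrho_k+\tfrac1k\ \text{ in }B_3,\qquad u_i^k=u_i*\varrho_k\ \text{ on }\p B_3.
\]
Then $f_1^k\leq f_0^k$, with equality in case (i). Hence $u_0^k\leq u_1^k$. Moreover, $u_i^k\to u_i$ locally uniformly in $B_3$.

Fix a large $k$. On $\Omega=B_2$, set $r=1/(2n+5)$ and
\[
u=\frac{u_0^k+u_1^k}2,\qquad v=u_1^k-u_0^k,\qquad A=\int_0^1\cof\big((1-s)D^2u_0^k+sD^2u_1^k\big)\,ds.
\]
Then $\dv A=0$ and $\dv(ADv)=f_1^k-f_0^k$. The cofactor map is monotone on positive definite matrices, because for a unit vector $e$ the number $(\cof X)e\cdot e$ is the determinant of the quadratic form $X$ restricted to $e^\perp$. From
\[
2\min\{s,1-s\}D^2u\leq(1-s)D^2u_0^k+sD^2u_1^k\leq2D^2u
\]
we get $n^{-1}U\leq A\leq2^{n-1}U$. So \eqref{struct} holds with $\Lambda=2^{n-1}$. For large $k$, we also have $|Du|\leq4(M+1)$ in $B_2$ and $\omega_u(r)\geq h/4$. Thus Theorem \ref{main} applies, with $\Omega_\delta=B_1$ and constants independent of $k$. In case (i) it gives $\sup_{B_1}v\leq C\inf_{B_1}v$, and we let $k\to\infty$.

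For (ii), let $x\in B_1$. The section $S=S_u(x,h/4)$ lies in $B_r(x)\subset\Omega_r$; see \eqref{small} below. The function $\phi=h/4-(u-\ell_x)$ is positive in $S$ and vanishes on $\p S$. Since $v\geq0$, Green's identity and Theorem \ref{main}(ii) yield
\[
\int_S\phi\,(f_0^k-f_1^k)\,dx\leq\int_Sv\tr(AD^2u)\,dx\leq n\Lambda\|v\|_{1,\Omega_r}\leq C\inf_{B_1}v.
\]
We have $\phi\geq h/8$ on a ball $B_c(x)$ with $c=c(M,h)>0$. Covering $B_1$ by a bounded number of these balls, we find $\int_{B_1}(f_0^k-f_1^k)\,dx\leq C\inf_{B_1}v$. Now let $k\to\infty$, using the lower semicontinuity of mass on open sets under weak convergence.
\end{proof}

\subsection{The role of strict convexity}

\begin{proof}[Proof of Theorem \ref{char}]
Assume (a), and let $r=\rho/(4(2n+5))$. By compactness, the modulus of $u_0$ on $B$ satisfies $\omega_{u_0}(r)=:2h>0$. If $|u-u_0|\leq h/4$ in $B$, then $\omega_u(r)\geq h$. By convexity, $Du$ is bounded on $B_{3\rho/4}(x_0)$ in terms of $u_0$ and $B$. Applying \eqref{HI} on this smaller ball gives (b).

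Now suppose that $u_0$ is affine on a segment. Subtract a supporting affine function at the midpoint, and apply a similarity transformation. We may then assume that $u_0\geq0$, that $B=B_1\subset\subset\Omega$, and that $u_0(x_1,0)=0$ for $|x_1|\leq1$, where $x=(x_1,x')$.

Fix any $\e>0$. The convex function $(u_0-\e/2)^+$ vanishes near this closed diameter. Mollifying it, we obtain a smooth convex function $\tilde u$ on $\overline B$, with $|\tilde u-u_0|\leq3\e/4$, which vanishes in $T=B\cap\{|x'|<a\}$ for some $a\in(0,1)$. For $\tau\in(0,1)$, the potential
\[
u=\tilde u+\frac\e4\big(\tau^2x_1^2+|x'|^2\big)
\]
satisfies $|u-u_0|\leq\e$ in $B$. In $T$, equation \eqref{LMA} becomes
\begin{equation}\label{tube}
D_{11}v+\tau^2\Delta_{x'}v=0.
\end{equation}
Choose a smooth function $g(x')\in[0,1]$ with $g=1$ for $|x'|\leq a/8$ and $g=0$ for $|x'|\geq a/4$. Let $v_\tau$ solve \eqref{LMA} in $B$ with boundary values $g$. Then $0\leq v_\tau\leq1$.

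Let $z'=0$ or $|z'|=a/2$, so that $g$ is constant on $\{|x'-z'|\leq a/8\}$. The function
\[
\beta(x)=64a^{-2}\big(|x'-z'|^2+(n-1)\tau^2(1-x_1^2)\big)
\]
solves \eqref{tube}, is nonnegative in $B$, and is at least $1$ where $|x'-z'|=a/8$. The maximum principle in $B\cap\{|x'-z'|<a/8\}$ gives $|v_\tau-g(z')|\leq\beta$ there. Hence, as $\tau\to0$, we have $v_\tau(0)\to1$, while $v_\tau(0,z')\to0$ for $|z'|=a/2$. These points lie in $B_{1/2}$, so (b) fails.
\end{proof}

\subsection{Oscillation decay and Liouville theorems}

\begin{proof}[Proof of Corollary \ref{liou}]
(i) Write $S_t=S_u(x_0,t)$. By John's lemma and the invariance of $\Theta$, we may assume that $\ell_{x_0}=0$, $h=1$ and $B_1\subset S_2\subset B_n$. Then $\mu(S_2)\leq\Theta_0/|B_1|$. Aleksandrov's maximum principle \cite[Theorem 1.4.2]{G} states that
\[
(2-u(x))^n\leq C(n)\dist(x,\p S_2)\,\mu(S_2)\quad\text{in }S_2.
\]
Hence $|Du|\leq2/\dist(\cdot,\p S_2)\leq C(n)\Theta_0$ in $S_{3/2}$, and Theorem \ref{weak} applies on the domain $S_{3/2}$. Also $\mu(S_{1/4})\geq c(n,\Theta_0)$; see \eqref{mass} below. Apply the theorem to $v-\inf_{S_1}v$ and to $\sup_{S_1}v-v$, and add the results. This gives
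\[
\osc_{S_1}v\leq C(n,\Theta_0)\Big(\osc_{S_1}v-\osc_{S_{1/4}}v\Big),
\]
which is (i).

(ii) Since $D^2u>0$, the sections at $x_0$ are bounded. They exhaust $\R^n$, so (i), applied along a sequence $h\to\infty$, gives $\osc_{\R^n}v\leq\theta\osc_{\R^n}v$.

(iii) We may assume $\inf v=0$. Theorem \ref{char}, applied to $v(R_k\,\cdot)$ in $B_2$, gives $\sup_{B_{R_k}}v\leq C\inf_{B_{R_k}}v$ for large $k$. The right-hand side tends to $0$.
\end{proof}

\section{Harnack inequality for arbitrary Monge--Amp\`ere measures}\label{HI_sect}

In this section we prove Theorems \ref{weak} and \ref{main}. We assume \eqref{size} and \eqref{struct} throughout. The letters $c,C,c_1,C_1,\dots$ denote positive constants depending only on $n,\Lambda,M,h$.

\subsection{Estimates valid for every potential}
The maps $Du$ and $x\mapsto x+Du(x)$ are injective, and $\tr U\leq\det(I+D^2u)$. By \eqref{size} and a change of variables,
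\begin{equation}\label{total}
\mu(\Omega)+\int_\Omega\tr U\,dx\leq C.
\end{equation}
Suppose $S_u(x,t)\subset\subset\Omega$ and $|q|<t/M$. The function $u(y)-\ell_x(y)-q\cdot(y-x)$ vanishes at $x$ and is positive on $\p S_u(x,t)$, so it has an interior minimum. Thus $Du(S_u(x,t))\supset B_{t/M}(Du(x))$, and
\begin{equation}\label{mass}
\mu(S_u(x,t))\geq|B_{t/M}|.
\end{equation}
By \eqref{struct}, for every $x\in\Omega$,
\begin{equation}\label{barrier}
\cL(u-\ell_x)=\frac{\tr(AD^2u)+\dv A\cdot(Du-Du(x))}{\det D^2u}\leq C_0:=\Lambda(n+M).
\end{equation}

Let $D\subset\subset\Omega$ be a ball or a section; in either case $\p D\in C^{3,\alpha}$. Suppose that $\phi\in C^2(\overline D)$ and $v\in W^{2,n}(D)$ are nonnegative, and that $\phi=0$ on $\p D$. The outer conormal derivative of $\phi$ is then nonpositive, so Green's identity gives
\begin{equation}\label{GI}
\int_Dv\,\cL\phi\,d\mu\leq\int_D\phi\,\cL v\,d\mu.
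\end{equation}
For $\lambda\geq0$ and $g\in C_c^\infty(D)$, let $G_\lambda g\in C^2(\overline D)$ be the solution of
\[
(\lambda-\cL)G_\lambda g=g\ \text{ in }D,\qquad G_\lambda g=0\ \text{ on }\p D.
\]
The operator $G_\lambda$ is symmetric with respect to $\mu$. We write $\cE(\phi,\xi)=\int_DAD\phi\cdot D\xi\,dx$.

\begin{lem}[ABP, Green operator and Sobolev estimates]\label{green}
Let $\lambda\geq0$. The following hold with $C$ independent of $\lambda$.
\begin{enumerate}
\item[(i)] Let $O\subset\subset\Omega$ be open. If $\phi\in C^2(O)\cap C(\overline O)$ satisfies $(\cL-\lambda)\phi\geq-|g|$ in $O$ and $\phi\leq0$ on $\p O$, then $\sup_O\phi\leq C\|g\|_{n,O}$.
\item[(ii)] $\|G_\lambda g\|_{\infty,D}\leq C\|g\|_{n,D}$ and $\|G_\lambda g\|_{n',D}\leq C\|g\|_{1,D}$.
\item[(iii)] $\|\phi\|_{2n',D}^2\leq C\cE(\phi,\phi)$ for all $\phi\in W_0^{1,2}(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
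In nondivergence form, $\cL$ has coefficient matrix $a=A/\det D^2u$ and a drift $b$ with $|b|\leq\Lambda$. The ABP estimate \cite[Theorem 9.1]{GT} bounds $\sup_O\phi$ by a multiple of $\|g/(\det a)^{1/n}\|_{L^n(O,dx)}$. The multiple is controlled by $n$, $\diam O$ and $\|b/(\det a)^{1/n}\|_{L^n(O,dx)}$. Since $(\det a)^{-1}\leq\Lambda^n\det D^2u$, these two norms are at most $\Lambda\|g\|_{n,O}$ and $\Lambda^2\mu(\Omega)^{1/n}$, respectively. With \eqref{total}, this proves (i) and the first estimate in (ii). The second follows by symmetry and duality.

By Riesz--Thorin interpolation between the two estimates in (ii), we have $\|G_0g\|_{2n',D}\leq C\|g\|_{2n/(n+1),D}$. These two exponents are conjugate. Therefore
\[
\Big(\int_D\phi g\,d\mu\Big)^2=\cE(\phi,G_0g)^2\leq\cE(\phi,\phi)\int_Dg\,G_0g\,d\mu\leq C\cE(\phi,\phi)\|g\|^2_{2n/(n+1),D},
\]
and (iii) follows by duality.
\end{proof}

\subsection{Weak Harnack inequality on one section}
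In this subsection, $S_t=S_u(x_0,t)$ and $D=S_h\subset\subset\Omega$. We subtract $\ell_{x_0}$ from $u$, so that $u\geq0$ and $S_t=\{u<t\}$.

\begin{lem}[Poincar\'e inequality]\label{poin}
For each $\sigma\in C^1(S_h)$, there is $m\in\R$ such that
\[
\int_{S_{h/2}}|\sigma-m|\,d\mu\leq C\Big(\int_{S_{3h/4}}UD\sigma\cdot D\sigma\,dx\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $P=Du(S_{h/2})$, $Q=Du(S_{3h/4})$ and $\rho=h/(4M)$. We claim that $Q$ contains the segment from any $p\in P$ to any $q\in\overline B_\rho$. Write $p=Du(x_p)$, and let $s\in(0,1]$. Let $x$ minimize
\[
(1-s)\big(u(x)-p\cdot x\big)+s\big(u(x)-q\cdot x\big)
\]
over $\overline{S_h}$. The first bracket is smallest at $x_p$, so the second bracket is no larger at $x$ than at $x_p$. Hence $u(x)\leq u(x_p)+\rho M<3h/4$. Thus $x$ is an interior minimum and $Du(x)=(1-s)p+sq$. This proves the claim.

Let $\sigma^*=\sigma\circ(Du)^{-1}$, and let $m$ be its average over $B_\rho$. Integrating along the above segments, as in \cite[Lemma 7.16]{GT}, we obtain
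\[
|\sigma^*(p)-m|\leq\frac{M^n}{n|B_\rho|}\int_Q|p-y|^{1-n}|D\sigma^*(y)|\,dy\qquad(p\in P).
\]
Integrate over $P$ and return to the variable $x$. Since $D\sigma^*(Du)=(D^2u)^{-1}D\sigma$, we get
\[
\int_{S_{h/2}}|\sigma-m|\,d\mu\leq C\int_Q|D\sigma^*|\,dy=C\int_{S_{3h/4}}|UD\sigma|\,dx.
\]
Now use $|U\xi|^2\leq(\tr U)\,U\xi\cdot\xi$, the Cauchy--Schwarz inequality and \eqref{total}.
\end{proof}

\begin{prop}[Lower bound for Green potentials]\label{lower}
Let $g\in C_c^\infty(S_{h/4})$ be nonnegative, with $\int g\,d\mu=1$. Then $G_\Lambda g\geq c$ in $S_{h/4}$.
\end{prop}

\begin{proof}
Put $W=G_\Lambda g$. Then $\cL W\leq\Lambda W$, and $W>0$ in $D$ by the strong maximum principle. Lemma \ref{green} gives $\|W\|_{n',D}\leq C$.

{\it Step 1: $W$ is bounded below on a set of definite measure.} Apply \eqref{GI} on $S_{h/2}$ to $W$ and $\phi=h/2-u$. By \eqref{barrier},
\[
\frac h4\leq\int_{S_{h/2}}\phi\,(\Lambda-\cL)W\,d\mu\leq\int_{S_{h/2}}W(\Lambda-\cL)\phi\,d\mu\leq\Big(\frac{\Lambda h}2+C_0\Big)\int_{S_{h/2}}W\,d\mu.
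\]
For $E=S_{h/2}\cap\{W\geq c_1\}$, the last integral is at most $c_1\mu(\Omega)+C\mu(E)^{1/n}$. Choosing $c_1$ small, we get $\mu(E)\geq c$.

{\it Step 2: $W$ is small only on a set of small measure.} Let $\sigma=\log W$ and $\eta=\min\{1,(7-8u/h)^+\}$. Then $\eta$ has compact support in $D$, equals $1$ in $S_{3h/4}$, and satisfies $|D\eta|\leq8M/h$. Testing $\cL W\leq\Lambda W$ with $\eta^2/W$ gives
\[
\int\eta^2AD\sigma\cdot D\sigma\,dx\leq2\int\eta AD\sigma\cdot D\eta\,dx+\Lambda\int\eta^2\,d\mu.
\]
By Young's inequality and \eqref{total},
\[
\int\eta^2AD\sigma\cdot D\sigma\,dx\leq4\int AD\eta\cdot D\eta\,dx+2\Lambda\mu(\Omega)\leq C.
\]
Lemma \ref{poin} now yields $\int_{S_{h/2}}|\sigma-m|\,d\mu\leq C$. Since $\sigma\geq\log c_1$ on $E$, Step 1 forces $m\geq-C$. Therefore $\int_{S_{h/2}}\sigma^-\,d\mu\leq C$, and
\begin{equation}\label{logdecay}
\mu\big(S_{h/2}\cap\{W<\e\}\big)\leq C|\log\e|^{-1}\qquad(0<\e<1).
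\end{equation}

{\it Step 3: The pointwise bound.} Let $\psi=\e(1-2u/h)-W$ and $O=\{x\in S_{h/2}:\psi(x)>0\}$. Then $\psi=0$ on $\p O$. In $O$ we have $W<\e$, and hence
\[
\cL\psi\geq-2\e C_0/h-\Lambda W\geq-C\e.
\]
By Lemma \ref{green}(i) and \eqref{logdecay}, $\psi\leq C\e|\log\e|^{-1/n}$ in $S_{h/2}$. Fix $\e=\e(n,\Lambda,M,h)$ so small that this is at most $\e/4$. Since $1-2u/h\geq1/2$ in $S_{h/4}$, we conclude that $W\geq\e/4$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Let $g$ be as in Proposition \ref{lower}. Let $k\in C_c^\infty(S_{h/4})$ be nonnegative, with $\|k\|_{n,D}\leq1$. By Lemma \ref{green}(ii) and Proposition \ref{lower}, there is $C_1$ such that
\[
\phi:=C_1G_\Lambda g-G_\Lambda k\geq0\quad\text{in }\overline{S_{h/4}}.
\]
In $D\setminus\overline{S_{h/4}}$ we have $(\Lambda-\cL)\phi=0$, and $\phi=0$ on $\p D$. By the maximum principle, $0\leq\phi\leq C_1G_\Lambda g$ in all of $D$. In particular, $\|\phi\|_{n',D}\leq C$. From \eqref{GI},
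\[
\int_Dv\,(C_1g-k)\,d\mu\geq\int_D\phi\,(\Lambda-\cL)v\,d\mu\geq-\int_D\phi|f|\,d\mu\geq-C\|f\|_{n,D}.
\]
Taking the supremum over $k$, we find
\[
\|v\|_{n',S_{h/4}}\leq C_1\int_Dvg\,d\mu+C\|f\|_{n,D}.
\]
The function $v$ is continuous, so letting $g\,d\mu$ concentrate at an arbitrary point of $S_{h/4}$ finishes the proof.
\end{proof}

\subsection{Heat kernel estimates and a mean value inequality for subsolutions}
From now on, we also assume \eqref{mod}. For $x,y\in\Omega$, we have $\ell_x(y)=2\ell_x(\frac{x+y}2)-u(x)\leq2u(\frac{x+y}2)-u(x)$. Hence
\begin{equation}\label{small}
u(y)-\ell_x(y)\geq h\ \text{ if }|x-y|\geq r,\qquad\text{that is,}\quad S_u(x,h)\subset B_r(x).
\end{equation}

In this subsection, we assume that the ball $D=B_{(2n+4)r}$ centered at the origin is compactly contained in $\Omega$. On $\overline D$, the operator $\cL$ is uniformly elliptic with H\"older continuous coefficients, although we have no control of the constants. We use this only for the following qualitative facts. The Dirichlet heat semigroup of $\cL$ on $L^2(D,\mu)$ has the form
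\[
P_tg(x)=\int_Dp_t(x,y)g(y)\,d\mu(y),
\]
where $p_t$ is continuous, symmetric and nonnegative, and $\int_Dp_t(x,y)\,d\mu(y)\leq1$. For $g\in C_c^\infty(D)$, the function $q=P_tg$ is a classical solution of $\p_tq=\cL q$ on $[0,\infty)\times\overline D$, and $\int_0^\infty P_tg\,dt=G_0g$.

\begin{prop}[Heat kernel estimates]\label{heat}
For all $t>0$ and $x,y\in D$:
\begin{enumerate}
\item[(i)] $p_t(x,y)\leq Ct^{-n}$;
\item[(ii)] $\int_{D\setminus B_{nr}(x)}p_t(x,z)\,d\mu(z)\leq(C_0t/h)^n$;
\item[(iii)] $p_t(x,y)\leq C$ if $|x-y|\geq2nr$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) H\"older's inequality and Lemma \ref{green}(iii) give
\[
\|\phi\|_{2,D}^{2+2/n}\leq\|\phi\|_{1,D}^{2/n}\|\phi\|_{2n',D}^2\leq C\|\phi\|_{1,D}^{2/n}\,\cE(\phi,\phi)\qquad(\phi\in W^{1,2}_0(D)).
\]
Let $g\in C_c^\infty(D)$ with $\|g\|_{1,D}\leq1$, and let $J(t)=\|P_tg\|_{2,D}^2$. Since $\|P_tg\|_{1,D}\leq1$, we have
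\[
J'=-2\cE(P_tg,P_tg)\leq-cJ^{1+1/n},
\]
so $J(t)\leq Ct^{-n}$. Thus $P_t$ maps $L^1(\mu)$ to $L^2(\mu)$ with norm at most $Ct^{-n/2}$. By symmetry, it maps $L^2(\mu)$ to $L^\infty$ with the same bound. Writing $P_t=P_{t/2}P_{t/2}$ gives (i).

(ii) Let $k\in C_c^\infty(D)$ satisfy $0\leq k\leq1$. Let $F$ be its support, and put $q(t,\cdot)=P_tk$. We claim that, for $j=0,1,2,\dots$,
\begin{equation}\label{ind}
q(t,x)\leq(C_0t/h)^j\quad\text{whenever }t>0,\ x\in D\text{ and }\dist(x,F)\geq jr.
\end{equation}
This is clear for $j=0$. Assume it for $j-1$, and fix $t$ and $x$ as in \eqref{ind}. Let $O=D\cap S_u(x,h)$ and $m=(C_0t/h)^{j-1}$. By \eqref{small}, the set $O$ does not meet $F$, and its points are at distance at least $(j-1)r$ from $F$. So $q(0,\cdot)=0$ in $O$, and $q\leq m$ in $[0,t]\times\overline O$. Consider the nonnegative function
\[
\beta(s,y)=\frac mh\big(u(y)-\ell_x(y)+C_0s\big).
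\]
By \eqref{barrier}, $\p_s\beta\geq\cL\beta$. On $\p O\cap\p D$ we have $q=0$, and on the rest of $\p O$ we have $\beta\geq m$. The parabolic maximum principle gives $q(t,x)\leq\beta(t,x)=mC_0t/h$. This proves \eqref{ind}. To get (ii), take $j=n$ and let $k$ increase to the characteristic function of $D\setminus\overline{B_{nr}(x)}$.

(iii) If $|x-y|\geq2nr$, then every $z\in D$ lies outside $B_{nr}(x)$ or outside $B_{nr}(y)$. By symmetry, (i) and (ii),
\[
p_{2t}(x,y)=\int_Dp_t(x,z)p_t(y,z)\,d\mu(z)\leq2\cdot Ct^{-n}\cdot(C_0t/h)^n.
\]
The right-hand side does not depend on $t$.
\end{proof}

The kernel bounds must now be localized. A smooth cutoff function is of no use, because we cannot bound $\cL$ applied to it. We use instead the gap between $u$ and an envelope of its tangent planes.

\begin{prop}[Mean value inequality]\label{mean}
If $v\in W^{2,n}(D)$ is nonnegative and $(\cL+\Lambda)v\geq-|f|$ in $D$, then
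\[
v(0)\leq C\big(\|v\|_{1,D}+\|f\|_{n,D}\big).
\]
\end{prop}

\begin{proof}
For a Lipschitz function $\phi$, we say that $\cL\phi\leq k$ \emph{weakly} in an open set $O\subset D$ if $-\cE(\phi,\xi)\leq\int k\xi\,d\mu$ for all nonnegative $\xi\in W^{1,2}(O)$ with compact support. By a partition of unity, this is a local property.

{\it Step 1: A truncated Green potential.} Let $g\in C_c^\infty(B_r)$ be nonnegative, with $\int g\,d\mu=1$. Set
\[
\psi=\int_0^1e^{\Lambda t}P_tg\,dt.
\]
Then $0\leq\psi\leq e^\Lambda G_0g$, so $\|\psi\|_{n',D}\leq C$. Let $N=D\setminus\overline B_{(2n+1)r}$. By parts (i) and (iii) of Proposition \ref{heat}, there is $C_1$ such that
\begin{equation}\label{psi}
(\cL+\Lambda)\psi=e^\Lambda P_1g-g\leq C_1-g\ \text{ in }D,\qquad\psi\leq C_1\ \text{ in }N.
\end{equation}

{\it Step 2: A cutoff function.} Let $Z=\overline D\setminus B_{(2n+3)r}$, and define
\[
\Gamma=\sup_{z\in Z}\ell_z,\qquad\zeta=\frac{C_1}h\,(u-\Gamma).
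\]
Then $\zeta$ is Lipschitz and nonnegative, and it vanishes on $Z$. By \eqref{small}, $\zeta\geq C_1$ in $B_{(2n+2)r}$. The mollifications $\Gamma_\e$ of $\Gamma$ are convex, and their gradients lie in the closed convex hull of $Du(\Omega)$. Hence $\tr(AD^2\Gamma_\e)\geq0$ and $|Du-D\Gamma_\e|\leq M$. As in \eqref{barrier}, it follows that $\cL(u-\Gamma_\e)\leq C_0$. Letting $\e\to0$, we get $\cL\zeta\leq C_0C_1/h$ weakly in $D$.

{\it Step 3: Gluing.} Define
\[
\phi=\psi\ \text{ in }B_{(2n+2)r},\qquad\phi=\min\{\psi,\zeta\}\ \text{ in }N.
\]
The two definitions agree on the overlap, where $\psi\leq C_1\leq\zeta$. So $\phi$ is Lipschitz, $0\leq\phi\leq\psi$, and $\phi$ is supported in $\overline B_{(2n+3)r}$.

In $N$, both $\cL\psi\leq C_2$ and $\cL\zeta\leq C_2$ hold weakly, with $C_2=C_1+C_0C_1/h$. The same is then true of their minimum. To see this, test the two inequalities with $\xi\chi_\e$ and $\xi(1-\chi_\e)$, where $\chi_\e=\min\{1,(\zeta-\psi)^+/\e\}$, and add them. The term containing $D\chi_\e$ is $\int\xi AD(\zeta-\psi)\cdot D\chi_\e\,dx\geq0$ and can be dropped. Then let $\e\to0$.

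Since $g=0$ and $\phi\leq C_1$ in $N$, we conclude from this and \eqref{psi} that
\[
\cL\phi\leq C-g-\Lambda\phi\quad\text{weakly in }D.
\]
Test this inequality with $\xi=\chi v$, where $\chi\in C_c^\infty(D)$, $0\leq\chi\leq1$, and $\chi=1$ near $\overline B_{(2n+3)r}$. Since $-\cE(\phi,\chi v)=\int_D\phi\,\cL v\,d\mu$, we obtain
\[
\int_Dvg\,d\mu\leq C\int_Dv\,d\mu-\int_D\phi\,(\cL+\Lambda)v\,d\mu\leq C\|v\|_{1,D}+\|\psi\|_{n',D}\|f\|_{n,D}.
\]
The constants do not depend on $g$. Letting $g\,d\mu$ concentrate at the origin proves the proposition.
\end{proof}

\subsection{Proof of the Harnack inequality}

\begin{proof}[Proof of Theorem \ref{main}]
(i) If $x\in\Omega_\delta$, then $B_{(2n+4)r}(x)\subset\Omega_r$. Translate $x$ to the origin and apply Proposition \ref{mean}.

(ii) For $x\in\Omega_r$, \eqref{small} shows that $S_u(x,h)\subset\subset\Omega$. By Theorem \ref{weak},
\begin{equation}\label{loc}
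\|v\|_{n',S_u(x,h/4)}\leq Cm(x),\qquad\text{where } m(x):=\inf_{S_u(x,h/4)}v+\|f\|_{n,\Omega}.
\end{equation}
We connect these estimates by a chain in the gradient image. Call $x,y\in\Omega_r$ \emph{neighbors} if $|Du(x)-Du(y)|\leq h/(8M)$. The affine function $\ell_x-\ell_y$ is nonnegative at $x$ and nonpositive at $y$, so it vanishes somewhere in $\Omega$. For neighbors, this gives $|\ell_x-\ell_y|\leq h/8$ in $\Omega$, and therefore
\begin{equation}\label{incl}
S_u(y,h/8)\subset S_u(x,h/4).
\end{equation}
By \eqref{mass}, $\mu(S_u(y,h/8))\geq c$. So \eqref{loc} and \eqref{incl} imply that $m(y)\leq Cm(x)$ whenever $x$ and $y$ are neighbors.

Let $\kappa=h/(16M)$. Choose $x_1,\dots,x_J\in\Omega_r$ whose gradients form a maximal $\kappa$-separated subset of $Du(\Omega_r)$. By \eqref{size}, $J\leq C$. The open balls $B_\kappa(Du(x_j))$ cover $Du(\Omega_r)$, which is connected because $\Omega_r$ is convex. Hence any two of the points $x_j$ are joined by a chain of at most $J$ neighbors. Moreover, every $x\in\Omega_r$ is a neighbor of some $x_j$. It follows that
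\[
\max_jm(x_j)\leq Cm(x)\leq C\big(v(x)+\|f\|_{n,\Omega}\big)\quad\text{for all }x\in\Omega_r.
\]
By \eqref{incl}, the sections $S_u(x_j,h/4)$ cover $\Omega_r$. Summing \eqref{loc} over the points $x_j$ proves (ii).

Finally, take $A=U$, $\Lambda=1$ and $f=0$. Then (i), H\"older's inequality with \eqref{total}, and (ii) give
\[
\sup_{\Omega_\delta}v\leq C\|v\|_{1,\Omega_r}\leq C\|v\|_{n',\Omega_r}\leq C\inf_{\Omega_r}v\leq C\inf_{\Omega_\delta}v,
\]
which is \eqref{HI}.
\end{proof}

\end{document}
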